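# A short proof of Gronwall's conjecture for 3-webs with two pencils of lines, and in general

Claude

*Autonomous unpublished manuscript*

**Abstract.** Agafonov proved, using computer algebra, that a non-hexagonal linear 3-web with two pencils of lines has only one linearization up to projective transformations. We give a short proof by hand. A second linearization would make the slope of the third foliation a rational expression in functions of $x$ alone and functions of $y$ alone. Comparing orders of vanishing in the equation $R_x+RR_y=0$ rules this out. One further argument removes the hypothesis on pencils and proves Gronwall's conjecture for all planar 3-webs.

## 1. Introduction

All objects are either real and $C^\infty$, or complex and holomorphic. A *3-web* on a connected surface $U$ consists of three pairwise transverse foliations. It is *hexagonal* if it is everywhere locally diffeomorphic to three families of parallel lines. A *linearization* is a local diffeomorphism $\varphi:U\to\mathbb P^2$ that maps each leaf into a line. Two linearizations $\varphi,\tilde\varphi$ are *equivalent* if $\tilde\varphi=G\circ\varphi$ for some $G\in PGL(3)$.

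**Theorem A** (Agafonov [1, Theorem 6]; see also [2]). *Suppose that a non-hexagonal 3-web has a linearization in which two of the foliations become pencils of lines. Then all its linearizations are equivalent.*

The other linearizations are not assumed to have any pencils. Our method also gives the general statement, conjectured by Gronwall [11] in 1912.

**Theorem B.** *Any two linearizations of a non-hexagonal 3-web are equivalent.*

### Previous work

Bol [4] showed that a non-hexagonal web has finitely many classes of linearizations. The bound 15 is given in [9, 10], and Vaona [16] sketched a bound of 11. Uniqueness was proved in several cases:

- by Bol [5], in particular when one foliation is a pencil in both linearizations;
- by Wang [17], when the curvature vanishes to order three at a point;
- by Agafonov [3], for webs with an infinitesimal symmetry;
- by Dufour [7], when a certain projective invariant of the two linearizations agrees at a point.

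The abstract of Shelekhov's paper [14] announces the general statement. I have not been able to examine that argument, and the later papers [7, 8] treat the conjecture as open. See [1] for further history, including an earlier programme of Smirnov.

The simplest previous proof of Theorem A known to me is Agafonov's. In [1] it uses projective differential invariants, repeated prolongation of an overdetermined system, and resultants computed in Maple. These lead to two polynomials of degrees 14 and 77. Their irreducibility reduces the problem to the main theorem of [3].

### What is new

The proof of Theorem A in §§2–4 needs no prolongation, elimination or computer calculation, and no earlier uniqueness or finiteness theorem for webs. Section 5 extends it to Theorem B.

The idea is as follows. The slope $R$ of the third foliation has no zeros or poles in the given coordinate patch. However, two inequivalent linearizations make $R$ a rational function on an auxiliary product of algebraic varieties. On that product it must have a zero or pole transverse to both coordinate derivations, and the order of this zero or pole gives a contradiction.

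We use only textbook facts. One is the local fundamental theorem of projective geometry: a diffeomorphism between connected open subsets of $\mathbb P^2$ that takes pieces of lines to pieces of lines is projective. The others are basic properties of divisors on normal varieties and generic smoothness in characteristic zero [12, II.6 and III.10].

Some ingredients are borrowed. The fact that two inequivalent linearizations determine the web belongs to the classical theory of correspondences between planes [6], and is the starting point of [17]. In Lemma 2, Step 1 is the usual argument behind Rosenlicht's lemma on units [13]. Step 3 is the shortest-sum argument familiar from differential Galois theory [15].

## 2. Two linearizations determine the third foliation

Call local coordinates $(x,y)$ *adapted* if the first two foliations are $x=\mathrm{const}$ and $y=\mathrm{const}$. The third is then $dy/dx=R(x,y)$, with $R$ nowhere zero. Put
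$$\kappa=(R_x/R)_y .$$
This is the coefficient of the Blaschke curvature. A change of adapted coordinates multiplies $R$ by a function of $x$ and a function of $y$, so the condition $\kappa(p)\neq0$ does not depend on the choice.

If $\kappa\equiv0$, then locally $R=k(x)l(y)$. In the coordinates $\int k\,dx$ and $\int dy/l$, the web then consists of three families of parallel lines. So a non-hexagonal web has $\kappa\ne0$ somewhere.

Write a linearization in an affine chart as $\varphi=(u,v)$, and let $[\,\cdot,\cdot\,]$ denote the determinant of two vectors. The coordinate curves have straight images, so $[\varphi_x,\varphi_{xx}]=[\varphi_y,\varphi_{yy}]=0$. Along any parametrized curve, the chain rule therefore gives
$$[\dot\varphi,\ddot\varphi]=[\varphi_x,\varphi_y]\,\bigl(\dot x\ddot y-\dot y\ddot x-A\dot x^2\dot y-B\dot x\dot y^2\bigr),\tag{1}$$
where
$$A=-\frac{2[\varphi_x,\varphi_{xy}]+[\varphi_y,\varphi_{xx}]}{[\varphi_x,\varphi_y]},\qquad 
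B=-\frac{[\varphi_x,\varphi_{yy}]+2[\varphi_y,\varphi_{xy}]}{[\varphi_x,\varphi_y]}.\tag{2}$$
The leaves of the third foliation also have straight images, so
$$R_x+RR_y=AR+BR^2.\tag{3}$$

Let $\tilde\varphi$ be a second linearization, and mark its data with tildes. Subtracting the two equations (3) and dividing by $R$ gives
$$(A-\tilde A)+(B-\tilde B)R=0.\tag{4}$$

Call a point $p$ *distinguishing* if some regular curve through $p$ has an inflection there (that is, $[\dot\varphi,\ddot\varphi]=0$) under one linearization but not under the other. This notion does not depend on coordinates, affine charts or the numbering of the foliations. By (1) and (4), it is equivalent to $B(p)\ne\tilde B(p)$. Near such a point,
$$R=-\frac{A-\tilde A}{B-\tilde B}.\tag{5}$$

**Lemma 1.** *If the web is not hexagonal and $\varphi,\tilde\varphi$ are not equivalent, there is a distinguishing point $p$ with $\kappa(p)\neq0$.*

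*Proof.* Suppose not. On a small open set where $\kappa\neq0$, the two linearizations straighten the same curves, so they differ there by a projective transformation. We may thus assume that the interior $W$ of $\{\varphi=\tilde\varphi\}$ is nonempty. It suffices to show that $W=U$. In the holomorphic case this is the identity theorem.

In the real case, suppose that $W$ has a boundary point $q$. Use $\varphi$ to identify a neighbourhood of $q$ with a plane disc, so that the leaves are chords. Take a point of $W$ close to $q$, and let $\Delta\subset W$ be the largest open disc centred at it. Its boundary circle contains a point $z\notin W$.

At least two leaves through $z$ are transverse to this circle, so they meet $\Delta$. The leaves of the same two foliations through any point $z'$ near $z$ also meet $\Delta$. The map $\tilde\varphi$ fixes a segment of each of these two leaves, so it maps each into its own line. Hence $\tilde\varphi(z')=z'$. This gives $z\in W$, a contradiction. ∎

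Finally, we express a linearization through functions of one variable. Choose the affine chart so that none of the three lines through $\varphi(p)$ is vertical. Near $p$, the lines of the $i$-th foliation are $v=s_iu+c_i$, where $s_i$ and $c_i$ are constant on its leaves. Thus
$$u=\frac{c_2(y)-c_1(x)}{s_1(x)-s_2(y)},\qquad v=s_1(x)\,u+c_1(x).\tag{6}$$

## 3. A valuation lemma

Let $K\subset\mathbb C((x))$ and $L\subset\mathbb C((y))$ be fields of formal Laurent series, countably generated over $\mathbb C$ and closed under differentiation. Inside the fraction field of $\mathbb C[[x,y]]$, let $S$ be the ring of finite sums $\sum k_il_i$ with $k_i\in K$ and $l_i\in L$. Let $F=KL$ be the fraction field of $S$. Both $S$ and $F$ are closed under $\partial_x$ and $\partial_y$.

If the $l_i$ are linearly independent over $\mathbb C$ and $\sum k_il_i=0$, then all $k_i=0$, by comparing coefficients of powers of $x$. In other words, $S=K\otimes_{\mathbb C}L$.

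**Lemma 2.** *Suppose that $R\in F^*$ is not a product $kl$ with $k\in K$, $l\in L$. Then there is a surjective valuation $\nu:F^*\to\mathbb Z$, zero on $K^*$ and $L^*$, with $\nu(R)\neq0$ and the following properties. For $\partial\in\{\partial_x,\partial_y\}$ and $h\in F^*$,*
$$\nu(h)\ge0\ \Longrightarrow\ \nu(\partial h)\ge0,\tag{7}$$
$$\nu(h)\ne0\ \Longrightarrow\ \nu(\partial h)=\nu(h)-1.\tag{8}$$

As usual, $\nu(0)=+\infty$. For example, if $K=\mathbb C(x)$, $L=\mathbb C(y)$ and $R=1+x+y$, one takes the order of vanishing along $x+y=-1$.

*Proof.* Call an irreducible hypersurface in a product of two irreducible varieties *oblique* if it projects dominantly to both factors. An oblique hypersurface meets every product of nonempty Zariski open sets.

**Step 1: $R$ has an oblique zero or pole.** Choose finitely generated extensions $K_0\subset K$ and $L_0\subset L$ of $\mathbb C$ with $R\in K_0L_0$. Write $K_0=\mathbb C(X)$ and $L_0=\mathbb C(Y)$, with $X,Y$ irreducible normal projective varieties. Since $S=K\otimes_{\mathbb C}L$, the field $K_0L_0$ is the function field of the normal variety $X\times Y$.

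Suppose that the divisor of $R$ has no oblique component. Then it equals $D\times Y+X\times E$ for divisors $D$ on $X$ and $E$ on $Y$. Choose a smooth point $b\in Y$ outside the support $|E|$. The function $k=R(\cdot,b)\in K_0^*$ has divisor $D$, so $R/k$ is regular on $X\times(Y\setminus|E|)$. As $X$ is projective, $R/k$ is constant on each fibre $X\times\{b'\}$ with $b'\notin|E|$. Hence $R/k\in L_0$, contrary to the hypothesis.

So $R$ has nonzero order along some oblique hypersurface $Z$.

**Step 2: the order along $Z$ extends to $F$.** Write $K=\bigcup K_n$ and $L=\bigcup L_n$ as increasing unions of finitely generated extensions of $\mathbb C$. Choose smooth affine models $X_n$ of $K_n$ and $Y_n$ of $L_n$, with $X_0\subset X$ and $Y_0\subset Y$ open. By generic smoothness, we can shrink them successively so that the field inclusions come from smooth morphisms $X_{n+1}\to X_n$ and $Y_{n+1}\to Y_n$.

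Put $Z_0=Z\cap(X_0\times Y_0)$, and suppose that an oblique $Z_n\subset X_n\times Y_n$ has been chosen. The image of $X_{n+1}\times Y_{n+1}$ is a product of nonempty open sets, so it meets $Z_n$. Let $Z_{n+1}$ be an irreducible component of the preimage of $Z_n$. Because the morphism is smooth, $Z_{n+1}$ is a hypersurface that dominates $Z_n$ and has multiplicity one in the preimage. Thus $Z_{n+1}$ is oblique, and the order along $Z_{n+1}$ extends the order along $Z_n$.

These orders define a surjective valuation $\nu:F^*\to\mathbb Z$ with $\nu(R)\ne0$. It is zero on $K^*$ and $L^*$ because every $Z_n$ is oblique. Its valuation ring $\mathcal O$ is the union of the local rings along the $Z_n$. Regular functions on $X_n\times Y_n$ lie in $S$, so
$$\mathcal O=\{P/Q:\ P,Q\in S,\ \nu(Q)=0\}.$$
The quotient rule now gives (7).

**Step 3: differentiation lowers the order.** Choose $\pi\in S$ with $\nu(\pi)=1$. We claim that $\nu(\partial_x\pi)=0$. Otherwise $\partial_x$ preserves $\pi\mathcal O$, and hence also the nonzero ideal $I=S\cap\pi\mathcal O$ of $S$.

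Choose a nonzero $P=\sum_{i=1}^n k_il_i\in I$ with $n$ as small as possible. The $l_i$ are then linearly independent over $\mathbb C$. Dividing by $k_1$, we may assume that $k_1=1$. The element $\partial_xP=\sum_{i\ge2}k_i'l_i$ of $I$ is a shorter sum, so it is zero. Hence every $k_i$ is constant, and $P\in L^*$. This contradicts $\nu(P)>0$ and proves the claim. In the same way, $\nu(\partial_y\pi)=0$.

Now let $h=\pi^mw$ with $m\neq0$ and $\nu(w)=0$. Then
$$\partial h=\pi^{m-1}\,(m\,w\,\partial\pi+\pi\,\partial w),$$
and the expression in parentheses has valuation zero. This proves (8). ∎

## 4. Proof of Theorem A

Let $\varphi$ be the linearization in which the first two foliations are pencils. Suppose that $\tilde\varphi$ is not equivalent to it, and take $p$ from Lemma 1.

By transversality, $\varphi(p)$ and the two centres of the pencils are not collinear. Choose an affine chart with origin $\varphi(p)$ and with the centres at infinity on the two axes. Its coordinates are adapted, and in them $\varphi=(x,y)$. So $A=B=0$, and (3) and (5) become
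$$R_x=-RR_y,\qquad R=-\tilde A/\tilde B.\tag{9}$$

From now on, replace all functions by their Taylor series at $p$. This respects sums, products, derivatives, composition, and division by functions that do not vanish at $p$. No convergence is needed, so the smooth case is included.

Write $\tilde\varphi$ in the form (6). Let $K$ be generated over $\mathbb C$ by $\tilde s_1,\tilde c_1$ and all their derivatives. Define $L$ likewise from $\tilde s_2,\tilde c_2$. By (6), (2) and (9), we have $R\in KL$. Since $\kappa(p)\neq0$, the series $R$ is not a product $k(x)l(y)$.

Lemma 2 gives a valuation with $m=\nu(R)\neq0$. By (8), taking valuations in $R_x=-RR_y$ yields
$$m-1=2m-1.$$
So $m=0$, a contradiction. ∎

## 5. Proof of Theorem B

Suppose that $\varphi,\tilde\varphi$ are not equivalent, and take $p$ from Lemma 1. Choose affine charts for both maps as in (6), with $\varphi(p)=(0,0)$. At $p$ we have $c_i=0$ and $dc_i=dv-s_i\,du\ne0$. We may therefore use
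$$x=c_1,\qquad y=c_2,\qquad t=c_3$$
as parameters of the three foliations. Any two of them are local coordinates at $p$.

Again pass to Taylor series at $p$. Let $K_i$ be the field generated over $\mathbb C$ by $s_i,c_i,\tilde s_i,\tilde c_i$ and all their derivatives with respect to $c_i$. Thus
$$K_1\subset\mathbb C((x)),\qquad K_2\subset\mathbb C((y)),\qquad K_3\subset\mathbb C((t)).$$
All three lie in the fraction field of the ring of formal power series at $p$.

**Any two of these fields generate the third.** Put $F=K_1K_2$. By (6), it contains $u,v,\tilde u,\tilde v$. By (2) and (5), it contains $R$. It therefore contains
$$s_3=\frac{v_x+Rv_y}{u_x+Ru_y},\qquad t=c_3=v-s_3u,$$
and likewise $\tilde s_3$ and $\tilde c_3$. Since $t\in F$, the derivation
$$\delta=t_x^{-1}\partial_x$$
preserves $F$. It acts as $d/dt$ on series in $t$. Hence $K_3\subset K_1K_2$.

The point $p$ is distinguishing for every numbering of the foliations. So the same argument applies in the coordinates $(y,t)$ and $(x,t)$, and gives
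$$F=K_1K_2=K_2K_3=K_1K_3.\tag{10}$$

**The valuation is zero on $K_3^*$.** Since $\kappa(p)\ne0$, Lemma 2 applies to $R$ with $K=K_1$ and $L=K_2$. Let $\nu$ be the resulting valuation. Exchanging the first two foliations replaces $R$ by $1/R$, so we may assume that $\nu(R)>0$.

Every $h\in K_3^*$ satisfies $h_x=-Rh_y$. If $\nu(h)\neq0$, then (8) would give $\nu(h_x)=\nu(h_y)=\nu(h)-1$, and so $\nu(R)=0$. Hence $\nu$ is zero on $K_3^*$.

In particular $\nu(t)=0$, so $\nu(t_y)\ge0$ by (7). Consequently
$$e:=1+\nu(t_x)=1+\nu(R)+\nu(t_y)\ge2.$$

**All values of $\nu$ are divisible by $e$.** Let $T$ be the ring of finite sums $\sum l_ih_i$ with $l_i\in K_2$ and $h_i\in K_3$. Since $\nu$ is zero on $K_2^*$ and $K_3^*$, it is nonnegative on $T$. Also $\delta T\subset T$, because $\delta$ kills $K_2$ and preserves $K_3$.

If $P\in T$ is nonzero and $\nu(P)>0$, then (8) gives
$$\nu(\delta P)=\nu(P)-1-\nu(t_x)=\nu(P)-e.$$
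By induction on the nonnegative integer $\nu(P)$, it follows that $e$ divides $\nu(P)$ for every nonzero $P\in T$.

By (10), $F$ is the fraction field of $T$. Hence $\nu(F^*)\subset e\mathbb Z$ with $e\ge2$. This contradicts the surjectivity of $\nu$. ∎
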